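# Dense non-uniqueness in simultaneous source and attenuation recovery for SPECT

Claude

*Autonomous unpublished manuscript*

**Abstract.** The identification problem of SPECT asks whether the attenuated Radon transform $R_af$ determines both the source $f$ and the attenuation $a$. Radial counterexamples are known, while local uniqueness holds under restrictions on the support of the perturbation or with additional scattering data. We prove that with ballistic data alone, local uniqueness fails everywhere: the map $(a,f)\mapsto R_af$ is injective on no nonempty $C^\infty$-open set of nonnegative pairs supported in a disc. In fact, any two objects close to a given one produce exactly the same data once they are surrounded by suitable layers, which can be arbitrarily thin and faint. No symmetry or smallness of the object is needed. The linearized problem also has a kernel at a dense set of pairs. The proof is a convex integration scheme that converges in $C^\infty$.

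## 1. Introduction

### 1.1 Previous results

In SPECT, a radioactive source $f$ is observed through a body that absorbs photons at a rate $a$. In a planar slice, the unscattered (ballistic) photons give the attenuated Radon transform $R_af$. If $a$ is known, then $f$ is given by the inversion formulas of [1, 15]. In practice $a$ has to be found by a separate transmission scan. The *identification problem*, which goes back to [4], asks whether $R_af$ determines both functions.

Several results assume a special structure. Natterer [14] studied finitely many point sources. Hertle [9] and Solmon [16] showed that the constant attenuation in the exponential Radon transform is determined exactly when the source is not radial. Holman and Richardson [10] recovered piecewise constant attenuations under a non-cancellation condition, and [8] gives stability estimates for coefficients that are constant on known discs.

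For general smooth coefficients the theory is local. Bal and Jollivet [2] studied the problem through linearization and range conditions. Stefanov [17] associated a Hamiltonian flow with each pair. He proved local uniqueness and Hölder stability near generic pairs, for perturbations supported in a set that is non-trapping for this flow. Numerical experiments [12] show artifacts when trapping occurs. Courdurier, Monard, Osses and Romero [5] proposed to measure singly scattered photons as well. They inverted the resulting linearized operator for small attenuations, and deduced a local uniqueness theorem for a regularized nonlinear model.

On the negative side, radial pairs are not determined by their data [7, 17]. Apart from $f=0$, the counterexamples to the nonlinear problem that we know of in the literature are built from radial functions. This leaves open whether non-uniqueness is an accident of symmetry, and whether ballistic data give unrestricted local uniqueness near most pairs.

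### 1.2 Our approach: correcting the data with thin oscillating sheets

We answer both questions negatively. Every neighborhood of every smooth nonnegative pair supported in the unit disc contains two different pairs with the same data (Theorem 1 and Corollary 1). Thus a support restriction as in [17], extra data as in [5], or some other information is needed near every such pair.

We surround the object by a faint radial layer, in two versions whose data almost agree. The remaining defect is a small function of lines with no useful structure. We cancel it by a second order effect, using thin sheets in which the coefficients oscillate rapidly.

A sheet has four amplitudes, two for each object. Requiring that its first order effect be the same for both objects, in both directions along each line, imposes two conditions. In the remaining plane we choose a large, slowly modulated *carrier* and a small *signal* that encodes the defect. As in holography, their product has a prescribed mean. We tilt the sheets so that their other by-products can be removed by linear corrections. This step is repeated in annuli that accumulate at the unit circle.

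Cancelling an error by the mean of a product of oscillations is the idea of Nash [13]; see [11, 6] for later quantitative schemes. Oscillating layers that accumulate at the boundary appear in Boman's counterexample for weighted Radon transforms [3]. There the weight is a free function of point and direction, a freedom that we do not have. The formula for the difference of two sets of data and the use of radial solutions come from [17]. The sheets and the iteration below appear to be new.

Section 2 describes the model, and Section 3 expands the data to second order. Section 4 states the main results and then proves them.

## 2. Model description

### 2.1 Notation and functional framework

Let $\mathbb D$ be the closed unit disc. Let $\mathcal P$ be the set of pairs $(a,f)$ of nonnegative functions in $C^\infty(\mathbb R^2)$ supported in $\mathbb D$, with the $C^\infty$ topology. Let $\mathcal P_r$ consist of those supported in $\{|x|\le r\}$.

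We write $\ell=(s,\theta)\in\mathbb R\times S^1$ for the oriented line $t\mapsto x_t=s\theta^\perp+t\theta$, and $\bar\ell=(-s,-\theta)$ for its reverse. Put $X=\theta\cdot\nabla_x$ and $\langle z\rangle=(1+z^2)^{1/2}$. For functions of $(x,\theta)$ let
$$R[S](\ell)=\int S(x_t,\theta)\,dt,\qquad \mathcal I(S_1,S_2)(\ell)=\iint_{t<t'}S_1(x_t,\theta)S_2(x_{t'},\theta)\,dt\,dt'.$$
The beam transform and the attenuated Radon transform are
$$Ba(x,\theta)=\int_0^\infty a(x+t\theta)\,dt,\qquad R_af=R[e^{-Ba}f].$$

The norm $\|F\|_k$ is the largest sup norm of a derivative of order at most $k$. For functions depending on parameters, we write $F\in\mathcal S(\delta,\nu)$ if
$$\|F\|_k\le C_k\,\delta\,\nu^k\quad\text{for all }k\ge0,$$
with $C_k$ independent of the parameters. We then say that $F$ has *size* $\delta$ and *frequency* $\nu$. By *interpolation* we mean the inequality $\|F\|_k\le C\|F\|_0^{1-k/k'}\|F\|_{k'}^{k/k'}$, valid for $k\le k'$.

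### 2.2 A transport system for two objects

Fix $\beta\in[0,\frac12]$. A *state* is a quadruple $\mathbf p=(a,f,b,g)$ of smooth real functions supported in $\mathbb D$. It represents the two objects $(a,f)$ and $(\tilde a,\tilde f)=(a+\beta b,f+\beta g)$. Put
$$\mathbf M(\mathbf p)=\begin{pmatrix}-a-\beta b&-b&g\\0&-a&f\\0&0&0\end{pmatrix}.$$
Let $G(x,\theta)$ solve $XG=\mathbf M(\mathbf p)G$ with $G=I$ for $x\cdot\theta\le-1$. Let $G_\infty$ be its value at the far end of the line. Define a column and a row by
$$Y=Ge_3=(\dot u,u,1)^T,\qquad \xi=e_1^TG_\infty G^{-1}=(\xi_1,\xi_2,\xi_3).$$
Then $u$ and $\tilde u=u+\beta\dot u$ are the photon intensities of the two objects: $Xu+au=f$ and $X\tilde u+\tilde a\tilde u=\tilde f$. From $X\xi=-\xi\mathbf M(\mathbf p)$ we get
$$\xi_1=e^{-B\tilde a},\qquad \xi_1-\beta\xi_2=e^{-Ba},\qquad X\xi_3=-g\xi_1-f\xi_2 .$$
We also put $\gamma=\xi_2/\xi_1$ and $\omega=\dot u+\gamma u$. One has $X\gamma=b\,e^{\beta Bb}$.

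### 2.3 Elementary estimates

A *weight* of $\mathbf p$ is a real polynomial, of bounded degree and with bounded coefficients, in the entries of $G$, $G^{-1}$ and $G_\infty$. We regard it as a function on $\mathbb D\times S^1$.

**Lemma 1.** *Consider states that are uniformly bounded in sup norm, and let $W[\mathbf p]$ be a weight.*

*(a) On $\{\|\mathbf p\|_k\le E\}$, the map $\mathbf p\mapsto W[\mathbf p]$ is bounded and Lipschitz in $C^k$, with constants $C_k(1+E)^k$.*

*(b) Let $\delta\le1\le\nu$, $\mathbf p\in\mathcal S(1,\nu)$ and $\mathbf q\in\mathcal S(\delta,\nu)$. Then $W[\mathbf p]\in\mathcal S(1,\nu)$ and $W[\mathbf p+\mathbf q]-W[\mathbf p]\in\mathcal S(\delta,\nu)$.*

*Proof.* Expand $G^{\pm1}$ and $G_\infty$ in Picard series. The $j$-th term integrates a product of $j$ factors $\mathbf M(\mathbf p)$ over a simplex of volume at most $C^j/j!$. Taking $k$ derivatives produces at most $C_kj^k$ such products. Estimate them term by term, and telescope the products for the differences. ∎

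## 3. Inverse problem

### 3.1 Measurements and the defect

As in [5], the ballistic measurements are $\mathcal A_0[a,f]=R_af$. The *defect* of a state is the function of lines
$$\mathcal E(\mathbf p)=e_1^TG_\infty e_3=\xi Y=R\big[e^{-B\tilde a}(g-ub)\big].$$
It satisfies
$$\mathcal A_0[\tilde a,\tilde f]-\mathcal A_0[a,f]=\beta\,\mathcal E(\mathbf p),\tag{1}$$
and for $\beta=0$ it equals the differential $D\mathcal A_0[a,f](b,g)$. Our aim is to solve $\mathcal E(\mathbf p)=0$.

### 3.2 First and second differentials

Let
$$\mathcal L_{\mathbf p}\mathbf q=R[\xi\mathbf M(\mathbf q)Y],\qquad \mathcal Q_{\mathbf p}(\mathbf q)=\iint_{t<t'}\big(\xi\mathbf M(\mathbf q)G\big)(x_{t'},\theta)\,\big(G^{-1}\mathbf M(\mathbf q)Y\big)(x_t,\theta)\,dt\,dt'.$$
Thus $\mathcal Q_{\mathbf p}(\mathbf q)$ is a finite sum of terms $\mathcal I(W_1q,W_2q')$, where $W_1,W_2$ are weights and $q,q'$ are components of $\mathbf q$.

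The fundamental matrix of $\mathbf p+\mathbf q$ is $GU$, where $XU=G^{-1}\mathbf M(\mathbf q)GU$. Under the assumptions of Lemma 1(b), the Picard series for $U$ gives
$$\mathcal E(\mathbf p+\mathbf q)-\mathcal E(\mathbf p)-\mathcal L_{\mathbf p}\mathbf q-\mathcal Q_{\mathbf p}(\mathbf q)\in\mathcal S(\delta^3,\nu).\tag{2}$$

We need the pointwise versions of these operators. For a vector $\mathbf Z=(Z_a,Z_f,Z_b,Z_g)$, matrix multiplication gives
$$\begin{aligned}\xi\mathbf M(\mathbf Z)Y&=\xi_1(Z_g-\tilde uZ_b+\gamma Z_f-\omega Z_a),\\ \xi\mathbf M(\mathbf Z)^2Y&=-(Z_a+\beta Z_b)\,\xi\mathbf M(\mathbf Z)Y-Z_be^{-Ba}(Z_f-uZ_a).\end{aligned}$$
Given $(x,\theta)$, write $W_\pm=W(x,\pm\theta)$ and $[W]=W_+-W_-$. Let $\mathsf A\mathbf Z\in\mathbb C^2$ be the pair $(\xi\mathbf M(\mathbf Z)Y)_\pm$.

If $[\tilde u]\ne0$, then $\mathsf A$ has a unique right inverse $\mathsf B$ with values in $\{Z_a=Z_f=0\}$. If also $[\gamma]\ne0$, then $\ker\mathsf A$ contains unique real vectors of the form
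$$\mathbf v=\Big(1,\frac{[\omega]}{[\gamma]},0,*\Big),\qquad \mathbf v'=\Big(0,\frac{[\tilde u]}{[\gamma]},1,*\Big).$$
For both orientations they satisfy
$$\xi\mathbf M(t\mathbf v+t'\mathbf v')^2Y=-tt'D-t'^2e^{-Ba}\frac{[\tilde u]}{[\gamma]},\qquad D:=e^{-Ba}\Big(\frac{[\omega]}{[\gamma]}-u\Big).\tag{3}$$

## 4. Main results and proofs

### 4.1 Main theorems

The construction has two ingredients. To state them, fix $\frac34\le r<1$ and $P_0=(a_0,f_0)\in\mathcal P_r$. Put
$$v=1-|x|^2,\qquad \varrho(x)=\frac{1-r}{1-|x|},\qquad \varrho(\ell)=\min_{x\in\ell}\varrho(x),$$
with $\varrho=\infty$ for $|x|\ge1$. The object $P_0$ lies in $\{\varrho\le1\}$. The first ingredient is an approximate solution.

**Proposition 1.** *For $\Lambda$ large and $0\le\beta\le e^{-\Lambda}$ there is a state $\mathbf p^0=(a^0,f^0,b^0,g^0)$, equal to $(a_0,f_0,0,0)$ on $\{\varrho\le\frac32\}$, with the following properties, uniformly in $\beta$.*

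*(a) $\mathbf p^0\in\mathcal S(1,\Lambda)$, and $(a^0,f^0)\to P_0$ in $C^\infty$ as $\Lambda\to\infty$.*

*(b) $|b^0|\le a^0$ and $|g^0|\le f^0$. For $\varrho\ge4$,*
$$a^0=\Lambda^{-1}e^{-\varrho},\qquad f^0=\Lambda^{-\varrho^2},\qquad b^0=\Lambda^{-2}e^{-\varrho}\cos\Lambda v .$$

*(c) $\mathcal E(\mathbf p^0)$ vanishes on the lines with $\varrho\ge3$, and $\|\mathcal E(\mathbf p^0)\|_k\le C_{k,N}\Lambda^{-N}$ for all $k,N$.*

For each integer $n\ge10^4$ we will fix a small $\eta=\eta(n)>0$ and a large $k_*=k_*(n)\ge4n$. Given $\lambda>1$, we write
$$\mu=\lambda^{0.9},\qquad K=\lambda^\eta,\qquad L=\lambda^{\eta^2}.$$

**Definition 1.** A state $\mathbf p$ has *type* $(n,m,\lambda,\epsilon)$, where $m\ge4$, if:

- **(H1)** $\mathbf p-\mathbf p^0$ is supported in $\{\varrho\le m\}$, $\|\mathbf p-\mathbf p^0\|_0\le1$, and $a,f,\tilde a,\tilde f\ge0$.
- **(H2)** $\Lambda^{(m+4)^2}\le L$, and $\|\mathbf p-\mathbf p^0\|_k\le L\lambda^{k-n}$ for $n\le k\le k_*$.
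- **(H3)** $\lambda^{-2.2n}\le\epsilon\le\lambda^{-2.1n}$, $\|\mathcal E(\mathbf p)\|_0\le\epsilon$, and $\|\mathcal E(\mathbf p)\|_{3n}\le\epsilon\mu^{3n}$.

The second ingredient reduces the defect.

**Proposition 2.** *There are an absolute constant $c_0>0$, a number $\Lambda_0(P_0,r)$, and choices of $\eta(n)$ and $k_*(n)$ for which the following holds. Let $\Lambda\ge\Lambda_0$. Let $\mathbf p$ have type $(n,m,\lambda,\epsilon)$, with $m$ and $\lambda$ above thresholds that depend only on $n,P_0,r$. Put*
$$\lambda_+=K^{c_0}\lambda,\qquad\epsilon_+=\epsilon(\lambda/\lambda_+)^{2.15n}.$$
*Then there is a state $\mathbf p_+$ of type $(n,m+3,\lambda_+,\epsilon_+)$ such that $\mathbf p_+-\mathbf p$ is supported in $\{m+2<\varrho<m+3\}$ and*
$$\mathbf p_+-\mathbf p\in\mathcal S(\lambda_+^{-n-2},\lambda_+),\qquad \|\mathcal E(\mathbf p_+)\|_k\le C\big(\|\mathcal E(\mathbf p)\|_k+\epsilon\mu^k\big)\quad(k\le4n).\tag{4}$$
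*The constants depend only on $n,P_0,r$ and the order of differentiation.*

Iterating this step gives our main result.

**Theorem 1.** *Let $0<r<1$, $P_0\in\mathcal P_r$, $k\in\mathbb N$ and $\delta>0$. There is a neighborhood $\mathcal U$ of $P_0$ in $\mathcal P_r$ with the following property. For any $P_1,P_2\in\mathcal U$, equal or not, there are $P_1'\ne P_2'$ in $\mathcal P$, vanishing on $\{|x|\le r\}$, such that $\|P_1'\|_k,\|P_2'\|_k<\delta$ and*
$$\mathcal A_0[P_1+P_1']=\mathcal A_0[P_2+P_2']\quad\text{on all oriented lines.}$$

**Corollary 1.** *Let $|x_0|<1$. Every nonempty open subset of $\mathcal P$ contains two pairs with*
$$R_af=R_{\tilde a}\tilde f,\qquad a(x_0)\ne\tilde a(x_0),\qquad f(x_0)\ne\tilde f(x_0).$$
*In particular, the pairs that are not determined by their data are dense in $\mathcal P$. No stability estimate, with any modulus of continuity, holds for either coefficient on a nonempty open subset of $\mathcal P$.*

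If the added sources may be bright, the two sources need not be close.

**Corollary 2.** *Let $(a_0,f_1),(a_0,f_2)\in\mathcal P_r$ be arbitrary, with $r<1$. There are two pairs in $\mathcal P$ with the same data that equal $(a_0,f_1)$ and $(a_0,f_2)$, respectively, on $\{|x|\le r\}$. Their attenuations can be taken arbitrarily close to $a_0$.*

**Theorem 2.** *Let $r,P_0,k,\delta$ be as in Theorem 1, and let $b_0,g_0$ be smooth real functions supported in $\{|x|\le r\}$. There are $P'\in\mathcal P$ with $\|P'\|_k<\delta$, and a smooth pair $(b,g)\neq0$ supported in $\mathbb D$, such that $P'=0$ and $(b,g)=(b_0,g_0)$ on $\{|x|\le r\}$, and*
$$D\mathcal A_0[P_0+P'](b,g)=0 .$$

**Remark 1.** For a nonzero source and small attenuation, the differential of the ballistic and single scattering data together is injective [5, Theorem 4]. In that regime the scattered photons therefore remove the kernel found in Theorem 2.

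**Remark 2.** These are density statements. They do not say that every pair, or a Baire-typical pair, is undetermined. The construction also uses a source that decays towards the boundary. It does not cover classes in which $f$ has a positive lower bound on the whole domain.

### 4.2 Proofs

We first prove Proposition 1. We then study sheets to first and second order, and deduce Proposition 2. The theorems are proved last.

**Proof of Proposition 1.** Take a smooth $\chi:\mathbb R\to[0,1]$ with $\chi(t)=0$ for $t\le-\frac12$ and $\chi(t)=1$ for $t\ge0$. Put
$$a^0=a_0+\chi(\varrho-2)\Lambda^{-1}e^{-\varrho},\quad f^0=f_0+\chi(\varrho-2)\Lambda^{-\varrho^2},\quad b^0=\chi(\varrho-4)\Lambda^{-2}e^{-\varrho}\cos\Lambda v .$$
The functions $a^0$, $f^0$ and $\beta b^0$ are bounded in $C^\infty$, uniformly in $\Lambda$ and $\beta$. Hence so are $W=e^{-B(a^0+\beta b^0)}$ and the intensity $u$ of $(a^0,f^0)$.

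We seek $g=g(v)$ such that $R[Wg]=R[Wub^0]$ on the lines with $\varrho\ge2$. These lines meet only radial coefficients. With $w=1-s^2$ we have $v=w-t^2$ on the line, and $W$, $Wu$ are smooth functions of $(w,t)$. Their even parts in $t$ are smooth functions of $(w,t^2)$. So the equation reads
$$\int_0^w\frac{k_1(w,v)g(v)-k_2(w,v)b^0(v)}{\sqrt{w-v}}\,dv=0,$$
with $k_1,k_2$ bounded in $C^\infty$ and $k_1(w,w)=W(w,0)\ge c>0$. By Abel inversion it is equivalent to
$$\frac d{dw}\int_0^w(\mathsf k_1g-\mathsf k_2b^0)\,dv=0,\qquad \mathsf k_j(w,v)=\frac1\pi\int_0^1\frac{k_j(v+t(w-v),v)}{\sqrt{t(1-t)}}\,dt .$$
This is a Volterra equation of the second kind. Its solution has the form
$$g(w)=k_3(w)b^0(w)+\int_0^wk_4(w,v)b^0(v)\,dv,\tag{5}$$
with $k_3,k_4$ bounded in $C^\infty$. Put $g^0=\chi(\varrho-3)g$. This function vanishes to infinite order on the unit circle. Part (a) and the first assertion of (c) follow.

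The functions $\mathsf k_2$ and $\partial_w\mathsf k_2$ are controlled by $Wu$, $\partial_w(Wu)$ and $\partial_t^2(Wu)$. They are therefore bounded by $C\sup_{v\le w}(|f^0|+|\partial_vf^0|)$. Gronwall's inequality gives, for $\varrho\ge2$ and large $\Lambda$,
$$|g|\le C\,\Lambda^{-2}e^{-\varrho}\cdot\varrho^3(\log\Lambda)\,\Lambda^{-\varrho^2}\le f^0 .$$
This proves (b).

Integration by parts in (5) gives $g=\operatorname{Re}(e^{i\Lambda v}g_N)+O(\Lambda^{-N})$, where $g_N$ is bounded in $C^\infty$ and supported in $\{\varrho\ge\frac72\}$. The function $b^0$ has the same form. On lines with $\varrho\le3$, $|Xv|$ is bounded below on that region. Non-stationary phase gives $\|\mathcal E(\mathbf p^0)\|_0=O(\Lambda^{-N})$ for every $N$. Since $\mathcal E(\mathbf p^0)\in\mathcal S(1,\Lambda)$, interpolation completes (c). ∎

#### Conventions for Proposition 2

Fix $\mathbf p$ of type $(n,m,\lambda,\epsilon)$, with $\lambda$ large. Constants never depend on $\Lambda,\beta,m,\lambda,\epsilon$ or $\mathbf p$.

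We write $|F|\lesssim\delta$, or $F=O^*(\delta)$, if $|F|\le CK^{c}\delta$, and we put $\mathcal S^*(\delta,\nu)=\mathcal S(K^c\delta,K^c\nu)$. The exponents $c$ depend **only on $n$**. We choose $\eta$ after $n$, so that each such power $K^c$ is below $\lambda^{1/1000}$. Note that $\Lambda\le L=K^\eta$.

A function is *negligible* if its $C^{4n}$ norm is $O(\lambda^{-N})$, where $N$ can be made as large as we wish by carrying the expansions far enough. The functions that occur have size and frequency bounded by fixed powers of $\lambda$. By interpolation, it suffices to check negligibility in sup norm.

A function $F$ of lines is *acceptable* if $\|F\|_k\lesssim\epsilon\lambda^{-1/100}\mu^k$ for $0\le k\le4n$. Each of the following conditions is sufficient, the second by interpolation:

- **(A1)** $F\in\mathcal S^*(\epsilon\lambda^{-n/2},\lambda)$.
- **(A2)** $F\in\mathcal S^*(\epsilon\lambda^{10},\mu)$ and $\|F\|_0\lesssim\epsilon\lambda^{-1/50}$.

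To *mollify at frequency $\nu$* is to convolve, at scale $1/\nu$, with a fixed real, smooth, compactly supported kernel of integral one whose moments of orders $1,\dots,k_*$ vanish. For $\nu\ge\lambda^{1/200}$, let $\mathbf p_\nu$ be $\mathbf p^0$ plus the mollification of $\mathbf p-\mathbf p^0$. We abbreviate $\mathcal L_\nu=\mathcal L_{\mathbf p_\nu}$ and $\mathcal Q_\nu=\mathcal Q_{\mathbf p_\nu}$. We have $\mathbf p_\nu=\mathbf p^0$ on $\{\varrho\ge m+\frac14\}$, and
$$\mathbf p_\nu\in\mathcal S(1,\nu),\qquad\|\mathbf p_\nu\|_n\lesssim1,\qquad \mathbf p_\nu-\mathbf p_{\nu'}\in\mathcal S(L\nu'^{-n},\nu)\quad(\nu'\le\nu).\tag{6}$$

Put
$$\mathcal O=\{m+2<\varrho<m+3\},\qquad\mathcal O'=\{m+\tfrac94\le\varrho\le m+\tfrac{11}4\}.$$
Let $W$ be a weight of $\mathbf p_\nu$. On $\mathcal O$, the derivative $XW$ is a sum of weights multiplied by components of $\mathbf p^0$. Hence, on $\mathcal O$,
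$$X^jW\in\mathcal S(\Lambda^j,\nu),\qquad\|X^jW\|_n\lesssim\Lambda^j.\tag{7}$$

Call a line *good* if $\varrho(\ell)\le m+\frac12$. At a point $x\in\mathcal O$ of a good line, the subscript $+$ will refer to the outward orientation, $x\cdot\theta>0$.

**Lemma 2.** *The following holds for the state $\mathbf p_\nu$, where $\nu\ge\lambda^{1/200}$.*

*(a) $[\tilde u]\ge1/L$ at all points of $\mathcal O$ on good lines.*

*(b) Each good oriented line contains a segment of length $L^{-3}$ in $\mathcal O'\cap\{x\cdot\theta>0\}$ such that*
$$|[\gamma]|\ge1/L,\qquad|D_+|\ge1/L,\qquad|D_-|\le\tfrac12|D_+|$$
*at all points and directions within $L^{-3}$ of that segment that define a good line.*

*Proof.* Put
$$\mathfrak l=m^{-2}\Lambda^{-(m+1)^2},\qquad\mathfrak s=\Lambda^{-(m+2)^2},\qquad\mathfrak g=m^{-4}e^{-m}\Lambda^{-3}.$$
All three are much larger than $1/L$. For large $\lambda$ we have $\|\mathbf p_\nu-\mathbf p\|_0\le L^{-10}$ and $|\mathcal E(\mathbf p_\nu)|\le\mathfrak s$. The constants multiplying $\mathfrak l,\mathfrak s,\mathfrak g$ below depend only on $P_0$ and $r$.

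Before reaching $x$, the outward line crosses $\{m+\frac12\le\varrho\le m+1\}$. This annulus has width at least $cm^{-2}$, and both sources are at least $\frac12\Lambda^{-(m+1)^2}$ there. The sources of $\mathbf p$ are nonnegative everywhere, so $u_+,\tilde u_+\ge c\mathfrak l$.

Beyond $x$ we have $|f|,|g|\le\mathfrak s$. Thus $u_-$, $\dot u_-$ and $(\xi_3)_+$ are $O(\mathfrak s)$. This proves (a). Since $\omega=\dot u+\gamma u=(\mathcal E-\xi_3)/\xi_1$, it also gives $\omega_\pm=O(\mathfrak s)$.

The derivative of $[\gamma]$ along the outward line is $b^0$ times a factor that is at least one. The outward part of the line in $\mathcal O'$ contains an interval of length $cm^{-2}\Lambda^{-1}$ on which $|\cos\Lambda v|\ge cm^{-2}$. Hence $|[\gamma]|\ge c\mathfrak g$ at one of its endpoints. As $\|\gamma\|_1=O(L)$, half of this bound persists within distance $3L^{-3}$. There,
$$D_\pm=-(e^{-Ba}u)_\pm+O(\mathfrak s/\mathfrak g).$$
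Finally, $\mathfrak s/(\mathfrak g\mathfrak l)=m^6e^m\Lambda^{-2m}$ is uniformly small once $\Lambda\ge\Lambda_0(P_0,r)$. This proves (b). ∎

#### Sheets to first order

Take orthonormal coordinates $(x_1,x_2)$ centered at a point of $\mathcal O'$. Describe unoriented lines by $x_2=y+zx_1$, with $z=\infty$ for those parallel to $\{x_1=0\}$. A weight that multiplies a function of $(y,z)$ is evaluated where the line crosses $\{x_1=0\}$.

An *amplitude* is a smooth function $Z(y,z)$ supported in $\{|y|\le1/K,\ |z|\le5\}$. Suppose that it has frequency $\nu$, where $K\le\nu\le\sigma/K^2$ and $\sigma\le\lambda_+$. Put $Z^\flat=Z/\langle z\rangle$ and $\tau=K\nu/\sigma$. Fix an even cutoff $\chi_0\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$. The *sheet* with amplitude $Z$ and frequency $\sigma$ is
$$\begin{aligned}\mathcal HZ(x)&=\int e^{i\sigma(x_2-z'x_1)}\mathfrak a(x,z')\,dz',\\ \mathfrak a(x,z')&=\frac{\chi_0(x_1/\tau)}{2\pi}\,(\sigma Z^\flat-i\partial_yZ^\flat)(x_2-z'x_1,z').\end{aligned}\tag{8}$$
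It is supported in $\mathcal O\cap\{|x_1|\le\tau\}$. If $Z$ has size one, then $\mathfrak a\in\mathcal S(\sigma,\nu+1/\tau)$ and $\mathcal HZ\in\mathcal S(\sigma,\sigma)$.

Along a line, the phase in (8) has derivative $\sigma(\theta_2-z'\theta_1)$. Integration by parts gives the following rule.

> **(NS)** Let $0<d\le1$, and let $W$ and $\mathfrak a$ have frequency $d\sigma/K$. Then $R[W\mathcal HZ]$ is negligible on lines whose slope is at distance at least $d$ from the slopes in $\operatorname{supp}Z$.

**Lemma 3.** *Let $W$ be a weight of $\mathbf p_{\nu'}$, with $\nu'\le\nu$. Up to a negligible error, on all lines,*
$$R[W\mathcal HZ]=e^{i\sigma y}(WZ+\mathcal N_WZ).$$
*For each orientation, $\mathcal N_W$ is a finite sum of operators $\sigma^{-k}W_k\,\partial_{y,z}^{\,\iota}$, with $k\ge1$, $|\iota|\le k$, $W_k\in\mathcal S(\Lambda^k,\nu')$ and $\|W_k\|_n\lesssim\Lambda^k$. For $W=1$ we have $\mathcal N_W=0$.*

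*Proof.* For $|z|\ge6$ use (NS). For $|z|\le6$, expand $W$ along the line in powers of $x_1$. By (7), the remainder of order $j$ is $O((\Lambda\tau)^j)$, and $\Lambda\tau\le K^{-1/2}$. So it suffices to compute $R[x_1^j\mathcal HZ]$.

Write $Z^\flat(y,z)=\int e^{i\zeta y}\hat Z(\zeta,z)\,d\zeta$. The range $|\zeta|\ge K\nu$ is negligible. Each remaining $\zeta$ contributes to $\mathcal HZ$, on the line, the function
$$\chi_0(x_1/\tau)\,e^{i(\sigma+\zeta)y}\,\frac{\sigma+\zeta}{2\pi}\int\hat Z(\zeta,z')e^{i(\sigma+\zeta)(z-z')x_1}dz'.$$
The integral decays faster than any power of $\sigma|x_1|/\nu$, so the cutoff may be dropped. Multiply by $x_1^j$ and integrate with respect to arc length $\langle z\rangle dx_1$. Fourier inversion gives
$$\langle z\rangle e^{i(\sigma+\zeta)y}\,(i(\sigma+\zeta))^{-j}\,\partial_z^j\hat Z(\zeta,z).$$
Now expand in $\zeta/\sigma=O(1/K)$ and integrate in $\zeta$. ∎

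In the next two lemmas, $T=(T_+,T_-)$ is a pair of amplitudes, one for each orientation.

**Lemma 4.** *Let $\lambda^{1/200}\le\nu'\le\nu\le\sigma/K^3$. Let $T$ and a $\mathbb C^4$-valued amplitude $\mathbf Z^0$ belong to $\mathcal S(\delta,\nu)$ and be supported on good lines. There is $\mathbf Z\in\mathcal S(K\delta,K\nu)$, supported in the union of their supports, such that $\mathcal L_{\nu'}\mathcal H\mathbf Z-e^{i\sigma y}T$ is negligible. It is given by*
$$\mathbf Z=\mathbf Z^0+\sum_{j=0}^{N}(-\mathsf B\mathcal N)^j\,\mathsf B\,(T-\mathsf A\mathbf Z^0-\mathcal N\mathbf Z^0),\tag{9}$$
*where $N$ is large and $\mathcal N$ is a matrix of operators as in Lemma 3.*

*Proof.* Form $\mathcal H$ with $K\nu$ in place of $\nu$. By Lemma 3, $\mathcal L_{\nu'}\mathcal H\mathbf Z=e^{i\sigma y}(\mathsf A+\mathcal N)\mathbf Z$ up to a negligible error. By Lemma 2(a), $\mathsf B\in\mathcal S(L,L\nu)$ on good lines. On amplitudes of frequency $L\nu$, the operators $\mathsf B\mathcal N$ and $\mathcal N\mathsf B$ therefore multiply the size by at most $L^2\Lambda\nu/\sigma\le1/K$. They do not enlarge supports. The claim follows from
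$$(\mathsf A+\mathcal N)\sum_{j=0}^N(-\mathsf B\mathcal N)^j\mathsf B=I-(-\mathcal N\mathsf B)^{N+1}.\qquad∎$$

Call a real function of lines *removable* if it equals $\mathcal L_\mu\mathbf r$ plus an acceptable function, where $\mathbf r\in\mathcal S(K^c\epsilon\lambda^{n/3},\lambda_+)$ is real and supported in $\mathcal O$.

**Lemma 5.** *Let $\lambda^{1/100}\le\sigma\le\lambda_+$, and let $T\in\mathcal S(\delta,\sigma/K^3)$ be supported on good lines. Then $\operatorname{Re}(e^{i\sigma y}T)$ is removable in each of the following cases:*

*(a) $\sigma\ge K^3\mu$ and $\delta\le\epsilon\lambda^{n/4}$;*

*(b) $\delta\le\epsilon\lambda^{10}$.*

*Proof.* Apply Lemma 4 with $\mathbf Z^0=0$, $\nu=\sigma/K^3$ and $\nu'=\min(\nu,\mu)$. Put $\mathbf r=\operatorname{Re}\mathcal H\mathbf Z\in\mathcal S(K\delta\sigma,\sigma)$. If $\nu'=\mu$, we are done. Otherwise we are in case (b), and (6) gives $(\mathcal L_\mu-\mathcal L_{\nu'})\mathbf r\in\mathcal S^*(\delta\sigma\nu'^{-n},\mu)$. This satisfies (A2), because $\nu'^{-n}\le\lambda^{-50}$. ∎

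#### Sheets to second order

Now let $\lambda\le\sigma\le\lambda_+/K^2$ and $\mu\le\nu\lesssim\mu$, so that $\tau\lesssim\mu/\lambda$. Fix $|z_0|\le4$ and assume:

> **(G)** All lines within $1/K$ of $(y,z)=(0,z_0)$ are good. So are all lines with $|z|\ge5$ that pass within $1/K$ of the origin of the coordinates.

Consider amplitudes $Z\in\mathcal S(K^c,\nu)$ supported in $\{|y|+|z-z_0|\le CK^{-4}\}$. Call $Z$ a *signal* if $\operatorname{Im}Z\in\mathcal S^*(\mu/\lambda,\mu)$. Call it a *carrier* if $\|Z\|_{20}+\lambda\|\operatorname{Im}Z\|_{20}\lesssim1$.

**Lemma 6.** *Let $W_1,W_2$ be weights of $\mathbf p_\mu$, and let $H_j=\mathcal HZ_j$. Put $\delta=1/\lambda$ if $Z_1,Z_2$ are carriers, $\delta=\mu/\lambda$ if one is a carrier and the other a signal, and $\delta=\mu$ if both are signals. If $0\le\epsilon'\le\epsilon\lambda^{-1/20}/\delta$, then*
$$\epsilon'\Big(\mathcal I(W_1\operatorname{Re}H_1,\,W_2\operatorname{Re}H_2)-\tfrac14W_1W_2\operatorname{Re}Z_1\operatorname{Re}Z_2\Big)$$
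*is removable.*

*Proof.* Note that $\epsilon'\le\epsilon\lambda$. The ordered integral equals
$$\tfrac12\operatorname{Re}\mathcal I(W_1H_1,W_2H_2)+\tfrac12F,\qquad F=\operatorname{Re}\mathcal I(W_1H_1,W_2\overline{H_2}).$$

*Step 1: the doubled frequency.* On $|z|\le7$, formula (8) and the bound $\sigma\tau\lesssim\mu$ show that $\mathcal I(W_1H_1,W_2H_2)=e^{2i\sigma y}T$. Here $T\in\mathcal S^*(\lambda^2,\mu)$ is supported in $|y|\le CK^{-4}$.

For $|z-z_0|\ge K^{-2}$, including $z=\infty$, integrate by parts in $t$ with $t'-t$ fixed. The phase has derivative $\sigma(2\theta_2-(z'+z'')\theta_1)$, where $z',z''$ are the integration variables of the two sheets. Its modulus is at least $c\sigma K^{-2}$, so the integral is negligible there. We cut $T$ off to $|z-z_0|\le2K^{-2}$ and apply Lemma 5(b).

*Step 2: the mean on transversal lines.* On $|z|\le7$ we likewise have $F\in\mathcal S^*(\lambda^2,\mu)$. We claim that there
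$$F=\tfrac12W_1W_2\operatorname{Re}Z_1\operatorname{Re}Z_2+O^*(\delta).\tag{10}$$
Reversing the lines interchanges the two factors and preserves the estimates (7). So we may assume, here and in Step 3, that if there is a carrier then $Z_2$ is one. Put $\delta_1=1/\lambda$ if $Z_1$ is a carrier, and $\delta_1=\mu/\lambda$ otherwise.

Call a function of $x_1$ *Hermitian* if $h(-x_1)=\overline{h(x_1)}$. If $h,h'$ are Hermitian, then $\int h\overline{h'}\,dx_1$ is real.

For a carrier $Z$, Taylor's formula in the first argument and integration by parts in $z'$ give
$$\mathcal HZ(x_1,y+zx_1)=e^{i\sigma y}\Big(h(x_1)+O^*(\langle\lambda x_1\rangle^{-3})\Big),\qquad|h|\lesssim\lambda\langle\lambda x_1\rangle^{-5},\tag{11}$$
where
$$h(x_1)=\frac\sigma{2\pi}\int\operatorname{Re}Z^\flat(y,z')\,e^{i\sigma(z-z')x_1}dz'$$
is Hermitian.

Next, at points of the line with $|x_1|\le\tau$ and up to a negligible error,
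$$\begin{aligned}\int_{-\infty}^0H_1(x+t\theta)\,dt&=e^{i\sigma y}\big(\tfrac12Z_1(y,z)+J\big),\\ J&=\frac1{2\pi i\theta_1}\,\mathrm{p.v.}\!\int Z_1^\flat(y+\zeta x_1,z-\zeta)\,e^{i\sigma\zeta x_1}\frac{d\zeta}\zeta .\end{aligned}\tag{12}$$
Indeed, $\theta_1\partial_{x_1}(e^{i\sigma y}J)$ is (8) without its cutoff, and the cutoff has a negligible effect. Moreover $\sigma\tau=K\nu$, so at the entry point $x_1=-\tau\operatorname{sgn}\theta_1$ we have $J=-\frac12Z_1$ up to a negligible error.

Splitting the integral at $|\zeta|=\lambda^{-2}$ gives $|J|\lesssim\log\lambda\lesssim1$. Replacing the amplitude in $J$ by $\operatorname{Re}Z_1^\flat(y,z-\zeta)$ gives
$$J=iJ^0+O^*(\delta_1\langle\lambda x_1\rangle),\qquad J^0\text{ Hermitian},\quad|J^0|\lesssim1 .$$
In $\int_{-\infty}^0W_1H_1\,dt$ we may freeze $W_1$ at $x_1=0$, with an error $O^*(\delta_1)$. For a carrier this follows from (11). For a signal, integrate by parts using the bounded primitive (12) and $\tau\lesssim\mu/\lambda$.

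For two signals we now have $|F|\lesssim\int|H_2|\,dt\lesssim\mu$, which gives (10). If $Z_2$ is a carrier, then $\delta=\delta_1$, and (11) lets us freeze $W_2$ as well. Using Lemma 3 for $R[H_2]$, we obtain
$$F=W_1W_2\operatorname{Re}\Big(\tfrac12Z_1\overline{Z_2}+i\langle z\rangle\int J^0\,\bar h\,dx_1\Big)+O^*(\delta).$$
The last integral is real, and (10) follows.

Let $\psi(\theta)$ be a fixed cutoff equal to $0$ for $|z|\le6$ and to $1$ for $|z|\ge7$. By (10) and (A2), $\epsilon'(1-\psi)F$ differs from $\epsilon'$ times the main term in (10) by an acceptable function.

*Step 3: the mean on nearly parallel lines.* We have $\psi F=R[S]$, where
$$S=\psi\operatorname{Re}\Big(W_2\overline{H_2}\int_{-\infty}^0(W_1H_1)(x+t\theta,\theta)\,dt\Big).$$
On the support of $\psi$, the quantity $\phi=\theta_2-z'\theta_1$ is bounded away from zero. By integration by parts we may, with a negligible error, replace the inner integral by
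$$\sum_{j=0}^N\int e^{i\sigma(x_2-z'x_1)}\,\frac{(-X)^j(W_1\mathfrak a_1)}{(i\sigma\phi)^{j+1}}\,dz'.\tag{13}$$
We do so. Then $S$ is supported in $|x|\le CK^{-4}$. By (7), it has size $O^*(\lambda)$, frequency $\sigma$ in $x$ and frequency $\mu$ in $\theta$. Also $|\partial_\theta^kS|\lesssim\lambda$ for $k\le n$.

The $j$-th term of (13) is $O^*((K^c\mu/\lambda)^j)$. For a carrier, the terms with $1\le j\le10$ are $O^*(1/\lambda)$ on $|x_1|\le\tau/2$, while $\delta_1\langle\lambda x_1\rangle\gtrsim\mu/\lambda$ elsewhere. So in either case all terms with $j\ge1$ are $O^*(\delta_1\langle\lambda x_1\rangle)$.

In the term $j=0$, freeze $W_1$ at $(0,x_2)$, keep the even cutoff, and replace the amplitude by $\sigma\operatorname{Re}Z_1^\flat(x_2,z')$. This shows that (13) equals
$$e^{i\sigma x_2}\big(iJ^1+O^*(\delta_1\langle\lambda x_1\rangle)\big),$$
where $J^1=O^*(1)$ is Hermitian in $x_1$ for fixed $x_2,\theta$. If $Z_2$ is a carrier, (11) with $z=0$ now gives
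$$\Big|\int S\,dx_1\Big|+\int|x_1S|\,dx_1\lesssim\delta.\tag{14}$$
For two signals, (14) follows from $\int|S|\,dx_1\lesssim\lambda\tau\lesssim\mu$.

Interchange the axes, and describe these lines by $x_1=\hat y+\hat zx_2$. Fourier inversion in $\hat y$ gives
$$R[S]=\frac1\pi\operatorname{Re}\int_0^\infty e^{i\varsigma\hat y}\,T_\varsigma\,d\varsigma,\qquad T_\varsigma=\chi_0(K\hat y)\,\langle\hat z\rangle\int e^{-i\varsigma(x_1-\hat zx_2)}S(x,\theta)\,dx .$$
We treat three ranges of $\varsigma$.

- By (14), $|T_\varsigma|\lesssim\delta(1+\varsigma)$. After multiplication by $\epsilon'$, the range $\varsigma\le\lambda^{1/100}$ contributes $O^*(\epsilon\lambda^{-3/100})$ and satisfies (A2).
- The range $\varsigma\ge K\sigma$ is negligible, since $S$ has frequency $\sigma$ in $x$.
- In the remaining range, if $\varsigma<K^3\mu$, mollify $S$ in $\theta$ at frequency $\varsigma/K^3\ge\lambda^{1/200}$. This changes $e^{i\varsigma\hat y}T_\varsigma$ by an element of $\mathcal S^*(\lambda^{-49},\mu)$, and the total change times $\epsilon'$ satisfies (A2). Now $T_\varsigma\in\mathcal S(K^c\lambda,\varsigma/K^3)$ throughout the range, because $|x_2|\le CK^{-4}$. By (G), it is supported on good lines. Apply Lemma 5(b) to $\epsilon'K\sigma T_\varsigma$ and average over $\varsigma$.

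Thus $\epsilon'\psi F$ is removable. ∎

**Proof of Proposition 2.** Let $T$ be the mollification of $\mathcal E(\mathbf p)$ at frequency $\mu\lambda_+/\lambda$. By (H1) and Proposition 1(c), it is supported in $\Sigma=\{\ell:\varrho(\ell)\le m+\frac14\}$. Also $T\in\mathcal S^*(\epsilon,\mu)$. We construct $\mathbf p_+$ such that
$$\mathcal E(\mathbf p_+)=\mathcal E(\mathbf p)-T+\text{an acceptable function}.\tag{15}$$

*Step 1: placing the sheets.* Cover $\Sigma$ by $O(K^8)$ squares $Q_\alpha$ of side $K^{-4}$, with centers $\ell_\alpha\in\Sigma$ and bounded overlap. Choose $\chi_\alpha,\chi_\alpha'\in\mathcal S(1,K^4)$ supported in $Q_\alpha$ such that $\chi_\alpha\ge0$, $\sum\chi_\alpha\le1$ with equality on $\Sigma$, and $\chi'_\alpha=1$ on $\operatorname{supp}\chi_\alpha$.

On each $\ell_\alpha$ take the segment of Lemma 2(b). Among the directions whose angle is a multiple of $\pi/100$, choose one that makes an angle at least $\pi/12$ with $\ell_\alpha$, and at most $\pi/7$ with the radial direction at a point of the segment. This will be the direction of the $x_2$-axis. For any choice of origin on the segment, $\ell_\alpha$ has slope $|z_0|\le4$. Condition (G) holds, because the nearly parallel lines in (G) pass within $\frac34\le r$ of the center of $\mathbb D$.

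Split the indices into $l_0$ classes, where $l_0$ is an absolute constant. We require that within a class the chosen directions agree and the sets $Q_\alpha\cup\bar Q_\alpha$ are disjoint. Here $\bar Q_\alpha$ consists of the reversed lines.

Choose the origins on the segments one at a time, so that the slabs $\{|x_1|\le\lambda^{-1/20}\}$ within each class are disjoint. This is possible because $K^8\lambda^{-1/20}\ll L^{-3}$. Class $l\in\{1,\dots,l_0\}$ will use the frequency $\sigma_l=K^{1+3l}\lambda$. We put $\sigma_0=K\lambda$ and $c_0=3l_0+3$.

*Step 2: the amplitudes.* For $\ell\in Q_\alpha$, let $\mathbf v,\mathbf v',D^\alpha_\pm$ be the quantities of Section 3.2 for $\mathbf p_\mu$, evaluated where $\ell$ crosses $\{x_1=0\}$ in the $\alpha$-th coordinates. By Lemma 2(b), the function $\kappa=\sum\chi_\alpha D^\alpha_-/D^\alpha_+$ satisfies $|\kappa|\le\frac12$. Hence
$$\Phi(\ell)=\frac{T(\ell)-\kappa(\bar\ell)T(\bar\ell)}{1-\kappa(\ell)\kappa(\bar\ell)}$$
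belongs to $\mathcal S^*(\epsilon,\mu)$, is supported in $\Sigma$, and solves
$$\Phi(\ell)+\kappa(\bar\ell)\Phi(\bar\ell)=T(\ell).\tag{16}$$

Apply Lemma 4 with zero right-hand side, $\nu'=\mu$, a common $\nu=K^c\mu$, and the frequency of the class of $\alpha$, to the real amplitudes
$$\mathbf V^0_\alpha=\chi'_\alpha\mathbf v,\qquad \mathbf U^0_\alpha=\frac{4\chi_\alpha\Phi}{\epsilon D^\alpha_+}\,\mathbf v'.$$
Call the results $\mathbf V_\alpha$ and $\mathbf U_\alpha$. Both initial amplitudes lie in $\ker\mathsf A$, so every correction term in (9) contains $\mathcal N$. Thus $\mathbf U_\alpha-\mathbf U^0_\alpha\in\mathcal S^*(\mu/\lambda,\mu)$.

By (6) and Lemmas 1(a) and 2, the $C^n$ norms of $\mathbf V^0_\alpha$ and $\mathsf B$ are $O^*(1)$. A correction term carrying the factor $\sigma^{-k}$ involves at most $k$ derivatives. Its $C^{20}$ norm is therefore $O^*(\lambda^{-k})$ if $k\le n-20$, and $O^*(\mu^{20}(K^c\mu/\lambda)^k)$ otherwise. Hence $\|\mathbf V_\alpha-\mathbf V^0_\alpha\|_{20}\lesssim1/\lambda$. So the components of $\mathbf V_\alpha$ are carriers, and those of $\mathbf U_\alpha$ are signals.

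With $A=\lambda^{0.475}$, put
$$\mathbf q_\alpha=\epsilon^{1/2}\operatorname{Re}\mathcal H\big(A\mathbf V_\alpha+A^{-1}\mathbf U_\alpha\big).$$
Then $\mathcal L_\mu\mathbf q_\alpha$ is negligible. The coefficients $\epsilon A^2$, $\epsilon$ and $\epsilon A^{-2}$ are admissible values of $\epsilon'$ in the three cases of Lemma 6. Modulo removable functions, we get
$$\mathcal Q_\mu(\mathbf q_\alpha)\equiv\frac\epsilon4\,\xi\mathbf M\big(A\mathbf V^0_\alpha+A^{-1}\mathbf U^0_\alpha\big)^2Y\equiv-\chi_\alpha\Phi\,\frac{D^\alpha_\pm}{D^\alpha_+}.$$
Here we replaced the real parts of the amplitudes by $\mathbf V^0_\alpha,\mathbf U^0_\alpha$, and then used (3). The terms dropped have size $O^*(\epsilon(A^2/\lambda+\mu/\lambda+A^{-2}))$ and satisfy (A2). The signs $+$ and $-$ refer to $\ell\in Q_\alpha$ and to its reverse. By (16),
$$\sum_\alpha\mathcal Q_\mu(\mathbf q_\alpha)+T\quad\text{is removable.}\tag{17}$$

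*Step 3: interactions.* Let $\mathbf q^l$ be the sum of the $\mathbf q_\alpha$ in class $l$. Put $\mathbf p^{(0)}=\mathbf p_{K\lambda}$ and $\mathbf p^{(l)}=\mathbf p^{(l-1)}+\mathbf q^l$. By (6) and (H3),
$$\mathbf q^l\in\mathcal S(\epsilon^{1/2}\lambda^2,\sigma_l),\qquad\mathbf p^{(l)}-\mathbf p_\mu\in\mathcal S(L\lambda^{-0.9n},\sigma_l).$$
By (2) and Lemma 1(b), up to an error in $\mathcal S^*(\epsilon\lambda^{4-0.9n},\lambda)$, which satisfies (A1),
$$\mathcal E(\mathbf p^{(l)})-\mathcal E(\mathbf p^{(l-1)})=\mathcal L_\mu\mathbf q^l+(\mathcal L_{\mathbf p^{(l-1)}}-\mathcal L_\mu)\mathbf q^l+\mathcal Q_\mu(\mathbf q^l).$$
The first term on the right is negligible.

In the second term, the weights have frequency $\sigma_{l-1}=\sigma_l/K^3$. By (NS), the contribution of one sheet is negligible for $|z-z_0|\ge2K^{-2}$. For $|z|\le5$ it has the form $\operatorname{Re}(e^{i\sigma_ly}T')$, where $T'$ is supported in $|y|\le CK^{-4}$ and has frequency $\sigma_l/K^3$. The size of $T'$ is $L\epsilon^{1/2}\lambda^{2-0.9n}\le\epsilon\lambda^{n/4}$. After a cutoff in $z$, Lemma 5(a) shows that this contribution is removable.

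In the third term, two different sheets lie in disjoint parallel slabs. On each line, an ordered integral involving both is therefore either zero or a product of two single integrals. By Lemma 3 and the disjointness of the sets $Q_\alpha\cup\bar Q_\alpha$, such a product is negligible.

Sum over $l$, write $\mathbf q=\sum\mathbf q^l$, and use (17). Up to an acceptable function,
$$\mathcal E(\mathbf p_{K\lambda}+\mathbf q)=\mathcal E(\mathbf p_{K\lambda})-T+\mathcal L_\mu\mathbf r,$$
where $\mathbf r\in\mathcal S(K^c\epsilon\lambda^{n/3},\lambda_+)$ is supported in $\mathcal O$. By (2) and Lemma 1(b), subtracting $\mathbf r$ from the state changes the defect by $-\mathcal L_\mu\mathbf r$, up to an element of $\mathcal S^*(\epsilon\lambda^{n/3-0.9n},\lambda)$. This error satisfies (A1).

Set $\mathbf p_+=\mathbf p+\mathbf q-\mathbf r$. To obtain (15), it remains to replace $\mathbf p_{K\lambda}$ by $\mathbf p$. By (H2),
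$$\|\mathbf p-\mathbf p_{K\lambda}\|_{4n}\le CL\lambda^{3n}K^{4n-k_*}.$$
All the states involved have $C^{4n}$ norm $O(\lambda^{4n})$. By Lemma 1(a), the replacement costs an acceptable error if $k_*$ is large enough in terms of $n$ and $\eta$. This proves (15).

*Step 4: the new type.* The size of $\mathbf q-\mathbf r$ is at most $\lambda^{2-1.05n}\le\lambda_+^{-n-2}$. Together with (15), this gives (4). On $\mathcal O$, the attenuations and sources of both objects of $\mathbf p^0$ are at least $1/(2L)$. The supports of $\mathbf p_+-\mathbf p$ and $\mathbf p-\mathbf p^0$ are disjoint. So (H1) and the norm bounds in (H2) hold for $\mathbf p_+$.

The first inequality in (H2) persists as soon as $(m+7)^2\le(1+c_0\eta)(m+4)^2$. This fixes the threshold for $m$.

The bounds on $\epsilon_+$ in (H3) are immediate. By (15),
$$\|\mathcal E(\mathbf p_+)\|_0\le C\epsilon(\lambda/\lambda_+)^{3n}+CK^c\epsilon\lambda^{-1/100}\le\epsilon_+,$$
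$$\|\mathcal E(\mathbf p_+)\|_{3n}\le C\epsilon\mu^{3n}\le\epsilon\mu^{3n}(\lambda_+/\lambda)^{0.55n}=\epsilon_+(\lambda_+^{0.9})^{3n},$$
for small $\eta$ and large $\lambda$. This completes (H3). ∎

**Proof of Theorems 1 and 2.** Increasing $r$, we may assume $r\ge\frac34$.

*The initial state.* Take $n\ge\max(k,10^4)$, and fix $m$ above its threshold in Proposition 2. Put
$$\lambda=\Lambda^{(m+4)^2/\eta^2},\qquad\epsilon=\lambda^{-2.15n}.$$
These are fixed powers of $\Lambda$. By Proposition 1, for large $\Lambda$ the state $\mathbf p^0$ has type $(n,m,\lambda,\epsilon)$, with strict inequalities for its defect. Fix such a $\Lambda$, so large that Proposition 2 applies and
$$\|(a^0,f^0)-P_0\|_k+e^{-\Lambda}\|(b^0,g^0)\|_k+2/\lambda<\delta .$$

For Theorem 1, take $\beta=e^{-\Lambda}$ and
$$\mathbf p=\mathbf p^0+\big(P_1-P_0,\ (P_2-P_1)/\beta\big).$$
This state has the same type whenever $P_1,P_2\in\mathcal P_r$ lie in a small $C^{k_*}$ neighborhood $\mathcal U$ of $P_0$. For Theorem 2, take $\beta=0$ and $\mathbf p=\mathbf p^0+(0,0,tb_0,tg_0)$, with $t>0$ small.

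*Raising the regularity.* Apply Proposition 2 repeatedly with $n$ fixed. This gives states $\mathbf p^{[j]}$ of type $(n,m_j,\lambda_j,\epsilon_j)$. Here $m_j$ grows linearly, $\log\lambda_j$ grows geometrically, and $\epsilon_j\lambda_j^{2.15n}$ is constant. We claim that for large $j$, the state $\mathbf p^{[j]}$ also has type $(n+1,m_j,\lambda_j,\epsilon_j)$.

Condition (H1) does not involve $n$. The first inequality in (H2) eventually holds with $\eta(n+1)$, by the growth rates just stated. For each fixed $k'\ge n+1$, (4) and the disjointness of the supports give $\|\mathbf p^{[j]}-\mathbf p^0\|_{k'}=O(\lambda_j^{k'-n-1})$. This yields the rest of (H2).

The bounds on $\epsilon_j$ eventually hold because $2.1(n+1)<2.15n<2.2(n+1)$. Finally, put
$$e_j=\frac{\|\mathcal E(\mathbf p^{[j]})\|_{3n+3}}{\epsilon_j\,\lambda_j^{0.9(3n+3)}}.$$
By (4), $e_{j+1}\le C(e_j+1)(\lambda_j/\lambda_{j+1})^{0.55n}$, so $e_j\to0$. This proves the claim.

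*The limit.* After finitely many steps the claim holds and the thresholds for $n+1$ are exceeded. We then continue with $n+1$, later with $n+2$, and so on, making at least one step with each index.

The corrections have disjoint supports. By (4), after enlarging the thresholds if necessary, a correction made with index $n'$ and parameter $\lambda'$ has $C^{n'}$ norm at most $1/\lambda'$. Both $n'$ and $\lambda'$ tend to infinity. So the states converge in $C^\infty$ to a state $\mathbf p_\infty=(a,f,b,g)$ with
$$\mathcal E(\mathbf p_\infty)=0,\qquad\|\mathbf p_\infty-\mathbf p\|_k\le1/\lambda .$$
Its two objects are nonnegative, and $\mathbf p_\infty=\mathbf p$ on $\{\varrho\le6\}$. In particular $b=b^0\not\equiv0$ on $\{4\le\varrho\le6\}$.

For Theorem 1, put $P_1'=(a,f)-P_1$ and $P_2'=(\tilde a,\tilde f)-P_2$, and use (1). For Theorem 2, put $P'=(a,f)-P_0$ and divide $(b,g)$ by $t$. ∎

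**Proof of the corollaries.** For $P\in\mathcal P$, the dilations $P(\cdot/r)$ tend to $P$ as $r\uparrow1$. So a nonempty open subset of $\mathcal P$ contains a $C^k$ ball of $\mathcal P$ around some $P_0\in\mathcal P_r$, with $|x_0|<r<1$. Take $\varphi\ge0$ smooth and supported in $\{|x|\le r\}$, with $\varphi(x_0)>0$. Theorem 1 with $P_1=P_0$ and $P_2=P_0+t(\varphi,\varphi)$, for small $\delta$ and $t>0$, gives Corollary 1.

For Corollary 2, apply Theorem 1 with $P_0=(a_0,0)$ and $P_j=(a_0,tf_j)$, for small $t>0$. Then divide both resulting sources by $t$. ∎
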